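\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=0.9in]{geometry}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\parabold}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\newenvironment{pf}{\begin{proof}[\textbf{Proof}]}{\end{proof}}
\newenvironment{pfof}[1]{\begin{proof}[\textbf{Proof of #1}]}{\end{proof}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Attraction, Collisions and Chaos:\\Mean-Field Limits for All Odd Sub-Coulomb Forces}
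\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove propagation of chaos, without cutoff, for first-order particle systems in $\rr^d$ whose pair force is odd
and has a singularity $|x|^{-\gamma}$ weaker than Coulomb's, that is, $\gamma<d-1$.
Nothing is assumed about the sign of the force, its strength, or the existence of a potential.
For general odd forces, earlier results reached $\gamma<d/2-1$, and in the presence of noise also $\gamma<1$.

Beyond these thresholds particles can collide and stick together, and we make no attempt to prevent this.
We show instead that a group of boundedly many particles cannot propel itself.
This bounds the volume of the set of initial positions from which several groups meet, which in turn keeps all groups small.

Two theorems follow. Both come with an algebraic rate, start from independent particles with any bounded density,
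and hold for as long as the mean-field density stays bounded.
\begin{enumerate}[leftmargin=0.25in]
\item With noise: chaos propagates for $d\ge3$ and $\gamma<d-1$.
This derives the aggregation--diffusion equation from unsmoothed particles for every attractive Riesz potential $-|x|^{-s}$ with $0<s<d-2$.
\item Without noise: chaos propagates for $d\ge2$ and $\gamma<d-1$.
\end{enumerate}
\end{abstract}

\section{Introduction}\label{sect:intro}

Many models of chemotaxis, swarming and vortex motion consist of $N$ particles in $\rr^d$ obeying
\begin{equation}\label{eq:singular}
dX_i ~=~ \frac1N\sum_{j\ne i}K(X_i-X_j)\,dt+\sqrt{2\sigma}\,dB_i ,
\end{equation}
where $\sigma\ge0$ and the $B_i$ are independent Brownian motions.
If the particles start independently with density $\rho_0$, one expects them to remain nearly independent, with a density solving
\begin{equation}\label{eq:pde}
\partial_t\rho+\dv\big(\rho\,(K*\rho)\big) ~=~ \sigma\Delta\rho .
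\end{equation}
This is called \emph{propagation of chaos}. It is classical for Lipschitz $K$~\cite{Sznitman},
but the forces of interest blow up like $|x|^{-\gamma}$ at the origin.
When $\gamma<d-1$, the \emph{sub-Coulomb} range, a bounded density generates a Lipschitz velocity field,
so the local theory of~\eqref{eq:pde} does not depend on the sign or the structure of $K$.
The known derivations of~\eqref{eq:pde} depend on both. Is the singularity alone enough to decide the matter?

Strong singularities have been reached for repulsive and conservative Riesz forces by modulated energy~\cite{Serfaty,RS},
and for forces with controlled divergence by relative entropy and duality~\cite{JW,BDJ}.
Much less is known when the force may attract.
For $\sigma=0$, Hauray~\cite{Hauray} and Carrillo, Choi and Hauray~\cite{CCH} treat all $\gamma<d-1$ if the initial positions are well separated;
independent positions meet their condition when $\gamma<d/2-1$.
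H\"ofer and Schubert~\cite{HS} raise this exponent under a non-attraction hypothesis,
and Nguyen and Serfaty~\cite{NS} develop a multiscale stability theory for deterministic singular flows.
The duality method of Bresch, Duerinckx and Jabin~\cite{BDJ} allows any $\sigma\ge0$ and tolerates collisions,
but for general odd forces it also stops at $\gamma<d/2-1$.

Noise helps when it dominates the force at short distances. This covers $\gamma<1$~\cite{GQ,HRZ},
and logarithmic attraction ($\gamma=1$) of subcritical strength~\cite{FJ,BJW}.
For $\gamma>1$ the attraction wins at short distances. The attractive Riesz systems in this regime have been studied after smoothing the force
on a scale that shrinks slowly with $N$~\cite{ORT,CHJ}.
In dimension three, for example, we know of no earlier result without cutoff for any attractive potential $-|x|^{-s}$ with $0<s<1$.

\parabold{Contributions and Roadmap.}
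We settle the sub-Coulomb range for all forces that obey action and reaction, $K(-x)=-K(x)$.
Theorem~\ref{thm:noise} treats $\sigma>0$ and Theorem~\ref{thm:det} treats $\sigma=0$; see Figure~\ref{fig:main}.
(The remaining case, $d=2$ with noise, has $\gamma<1$ and was already known.)

Since~\eqref{eq:singular} has no classical meaning after a collision, we prove estimates that are uniform over \emph{all} odd regularizations of $K$
on sufficiently small scales, with no lower bound on the scale and no upper bound on the regularized force.
They therefore hold for every process obtained by removing the cutoff at fixed $N$.
Our results do not cover the Coulomb endpoint $\gamma=d-1$, nor forces that are not odd.

\begin{figure}[htp]
\centering
\begin{tabular}{|c|c|c|}
\hline
 & Earlier range, general odd force & This paper\\
\hline
$\sigma>0$, $d\ge3$ & $\gamma<\max\{1,\,d/2-1\}$~\cite{HRZ,BDJ} & $\gamma<d-1$ (Theorem~\ref{thm:noise})\\
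$\sigma=0$, $d\ge2$ & $\gamma<d/2-1$~\cite{Hauray,CCH,BDJ} & $\gamma<d-1$ (Theorem~\ref{thm:det})\\
\hline
\end{tabular}
\caption{Singularities $|x|^{-\gamma}$ for which chaos propagates from independent initial positions, without cutoff and without any assumption on sign or strength.}
\label{fig:main}
\end{figure}

Section~\ref{sect:prelim} fixes the setting and reduces both theorems to two statements about close encounters.
The proofs of that reduction are in the appendix. We now describe the two ideas that establish these statements.

\parabold{Confinement (Section~\ref{sect:confine}).}
A tight group of particles is subject to forces on which we have no bound.
The danger is that the group might race through space and disturb everyone else.
Oddness rules this out. A group that stays together is tied to its center of mass, and a group that splits leaves smaller groups to which the same reasoning applies.
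\begin{center}
\emph{A few particles can do anything to one another, but they cannot travel.}
\end{center}
This center-of-mass induction is familiar from point vortices~\cite{MP}.
We use it on microscopic scales, and for a number of particles that does not grow with $N$.

\parabold{Volume of Encounters (Section~\ref{sect:noise}).}
We put two particles in the same \emph{family} once they have come within a distance $r$, chosen so that
\[
N^{-1/(\gamma-1)} ~\ll~ r ~\ll~ N^{-1/(d-2)} .
\]
Above the left-hand scale, noise dominates a pair force. Below the right-hand scale, which is that of Brownian coagulation~\cite{HR}, a typical particle meets nobody.
There is room between the two exactly when $\gamma<d-1$.
By confinement, the members of a small family sweep out hardly more volume than Brownian paths do.
So each merger costs a factor of about $r^{d-2}$ in the volume of initial positions, while it gains only a factor $N$ in the choice of labels.

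Counting collision histories by volume goes back to Lanford~\cite{Lanford}.
To separate a few families from the other particles, we use a Girsanov transform on boundedly many labels, an idea of Jabir, Talay and Toma\v{s}evi\'c~\cite{JTT}.
Here the transform removes only the forces \emph{between} families. The forces inside a family are never estimated.

\section{Preliminary}\label{sect:prelim}

\subsection{Forces and Particle Systems}

Throughout, $d\ge2$ and $0<\gamma<d-1$.

\begin{definition}\label{def:force}
An \emph{odd force of order $\gamma$} is a $C^1$ map $K:\rr^d\setminus\{0\}\to\rr^d$ with $K(-x)=-K(x)$ and
\[
|K(x)|\le C_K\big(1+|x|^{-\gamma}\big),\qquad |\nabla K(x)|\le C_K\big(1+|x|^{-\gamma-1}\big).
\]
A \emph{regularization of $K$ at scale $\ep$} is any bounded, Lipschitz, odd map $\tK:\rr^d\to\rr^d$ that equals $K$ on $\{|x|\ge\ep\}$.
\end{definition}

A force of order $\gamma$ is also of every larger order. Write $[N]=\{1,\dots,N\}$ and $X_{ij}=X_i-X_j$.
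The \emph{regularized system} is
\begin{equation}\label{eq:system}
dX_i ~=~ \frac1N\sum_{j}\tK(X_{ij})\,dt+\sqrt{2\sigma}\,dB_i ,\qquad i\in[N],
\end{equation}
where the $X_i(0)$ are independent with density $\rho_0$, and independent of $B=(B_i)$.
A \emph{vanishing-cutoff solution} of~\eqref{eq:singular} is a limit in law, at fixed $N$ and in the uniform topology on $[0,T]$,
of the pairs $(X,B)$ given by a sequence of regularizations whose scales tend to zero.
Proposition~\ref{prop:limit} shows that such solutions exist and obey~\eqref{eq:singular} away from collisions.
We do not claim that they are unique; our theorems apply to all of them.

Constants $C$ may change from line to line. They never depend on $N$ or on $\tK$, which may itself vary with $N$.
We write \emph{w.h.p.}\ for ``with probability tending to one as $N\to\infty$''.

\subsection{Far Field and Near Field}

Fix a smooth $\chi:[0,\infty)\to[0,1]$ that vanishes on $[0,1]$ and equals one on $[2,\infty)$. For $0<\ell\le1$ let
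\[
K_\ell(x)=\chi(|x|/\ell)\,K(x),\qquad w_\ell(x)=1+\max\{|x|,\ell\}^{-\gamma-1}.
\]
The following bounds are checked in Appendix~\ref{app:prelim}:
\begin{equation}\label{eq:kernel}
|K_\ell|+|\nabla K_\ell|\le Cw_\ell,\qquad
|K_\ell(x)-K_\ell(y)|\le C\big(w_\ell(x)+w_\ell(y)\big)\min\{1,|x-y|\}.
\end{equation}
We separate far from near at the typical spacing $R:=N^{-1/d}$. The far field is controlled by
\[
\Lambda_X(t)=\sup_{y\in\rr^d}\frac1N\sum_j w_R\big(y-X_j(t)\big),
\]
which is continuous in $t$. The accumulated effect of the near field is measured by
\[
E_i(t)=\frac1N\sum_j\int_0^t(\tK-K_R)(X_{ij})\,ds,\qquad
e(t)=\frac1N\sum_i\min\Big\{1,\sup_{s\le t}|E_i(s)|\Big\}.
\]

\subsection{Coupling with the Mean-Field Process}

A \emph{bounded solution} of~\eqref{eq:pde} on $[0,T]$ is a weakly continuous family of probability densities $\rho_t$
that solves~\eqref{eq:pde} in distributions and has $\sup_t\|\rho_t\|_\infty<\infty$. We fix one, and allow constants to depend on $T$ and on this supremum.
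Since $\gamma+1<d$,
\[
\Lambda_0:=\sup_{t,y}\int\big(1+|y-x|^{-\gamma-1}\big)\rho_t(x)\,dx<\infty .
\]
Letting $\ell\to0$ in~\eqref{eq:kernel} shows that $u_t=K*\rho_t$ is bounded and Lipschitz, with constant $C(1+\|\rho_t\|_\infty)$.
For this reason, the usual fixed-point argument gives every bounded $\rho_0$ a bounded solution on some time interval.

Following~\cite{Sznitman}, we compare $X_i$ with the solution of
\[
dY_i=u_t(Y_i)\,dt+\sqrt{2\sigma}\,dB_i,\qquad Y_i(0)=X_i(0).
\]
The $Y_i$ are independent. By uniqueness for the linear Fokker--Planck or continuity equation with a bounded Lipschitz drift, $Y_i(t)$ has density $\rho_t$.
The quantity to be estimated is
\[
D(t)=\frac1N\sum_iD_i(t),\qquad D_i(t)=\min\Big\{1,\sup_{s\le t}|X_i(s)-Y_i(s)|\Big\}.
\]
If $D(T)\to0$ in probability, then $\EE D_i(T)\to0$ by exchangeability.
Hence for each fixed $m$ the paths $X_1,\dots,X_m$ converge in law to $m$ independent copies of $Y_1$, which is propagation of chaos on path space.

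Define $\Lambda_Y$ like $\Lambda_X$, with $Y$ in place of $X$.

\begin{lemma}\label{lem:Y}
There is a constant $M$ such that w.h.p.\ $\sup_{t\le T}\Lambda_Y(t)\le M$.
\end{lemma}

We will work up to the stopping time
\[
\tau=T\wedge\inf\{t\ge0:\Lambda_X(t)\ge M+1\}.
\]
The next proposition is a stability estimate in the style of~\cite{Hauray}, except that it asks for no lower bound on the distances between particles.

\begin{proposition}\label{prop:reduction}
Let $\sigma\ge0$ and $0<a<\min\{1/2,\,1-\gamma/d\}$. Suppose that the system~\eqref{eq:system} has the following two properties.
\begin{enumerate}
\item[(A)] For every $\delta>0$, w.h.p., at every time $t\le\tau$, every ball of radius $\ell\in[R,1]$ contains at most $N^{1+\delta}\ell^d$ particles.
\item[(B)] W.h.p.\ $e(\tau)\le N^{-a}$.
\end{enumerate}
Then w.h.p.\ $\tau=T$ and $D(T)\le CN^{-a}$.
\end{proposition}

\section{Confinement of Small Groups}\label{sect:confine}

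The following lemma is deterministic. It involves the range of the forces $F_{ij}$, but not their size.

\begin{lemma}\label{lem:confine}
There are constants $1=c_1\le c_2\le\cdots$ with the following property.
Let $I$ be a compact interval, let $\ell>0$, and let $x_1,\dots,x_n:I\to\rr^d$ be continuous with
\[
x_i(t)-x_i(s)=z_i(t)-z_i(s)+\sum_{j=1}^n\int_s^tF_{ij}\qquad(s,t\in I).
\]
Assume that $|z_i(t)-z_i(s)|\le\ell$ for all $s,t$, that the $F_{ij}$ are integrable with $F_{ij}=-F_{ji}$,
and that $F_{ij}(t)=0$ whenever $|x_i(t)-x_j(t)|>\ell$. Then $|x_i(t)-x_i(s)|\le c_n\ell$ for all $i$ and all $s,t\in I$.
\end{lemma}

\begin{pf}
We use induction on $n$. The case $n=1$ is immediate. Let $n\ge2$ and $c=c_{n-1}$.

Suppose first that at some time $s_0$ the points split into two nonempty sets at distance greater than $(2c+1)\ell$.
Let $J\ni s_0$ be the maximal subinterval of $I$ on which these sets are at distance greater than $\ell$.
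On $\overline J$ each set satisfies the hypotheses on its own, so each point stays within $c\ell$ of its position at time $s_0$.
The distance between the sets therefore exceeds $\ell$ on all of $\overline J$. Thus $J=I$, and the conclusion holds with constant $c$.

Otherwise the diameter of the configuration is at most $(n-1)(2c+1)\ell$ at all times.
By antisymmetry, its center of mass moves by at most $\ell$. So $c_n=2(n-1)(2c+1)+1$ works.
\end{pf}

As a first application, we remove the cutoff.

\begin{proposition}\label{prop:limit}
Fix $N$. Every sequence of regularizations with scales $\ep_n\to0$ has a subsequence along which the solutions $(X^n,B)$ of~\eqref{eq:system} converge in law.
Every limit $(X,B)$ has the following properties.
\begin{enumerate}
\item Almost surely, $X_i$ satisfies~\eqref{eq:singular} on every compact time interval on which it meets no other particle.
\item For all $x>0$, $\PP(D(T)>x)\le\liminf_n\PP(D^n(T)>x)$ along the subsequence, where $D^n$ is computed from $X^n$.
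\end{enumerate}
\end{proposition}

\begin{pf}
Take $\ell\ge\ep_n$ and a time interval of length $h$. Apply Lemma~\ref{lem:confine} to all $N$ particles,
putting the noise and the forces between particles more than $\ell$ apart into $z_i$. Each particle moves by at most
\[
c_N\big(\ell+\sqrt{2\sigma}\,\omega_B(h)+C_K(1+\ell^{-\gamma})h\big),
\]
where $\omega_B$ is the modulus of continuity of $B$. Choosing first $\ell$ and then $h$ small gives tightness.
By Skorokhod's theorem we may realize a convergent subsequence with almost sure uniform convergence.
On an interval as in Part 1, the forces acting on $X^n_i$ then converge uniformly, which proves that part.
Finally, $Y$ is a continuous function of $(X(0),B)$, so $\{D(T)>x\}$ is an open set of paths $(X,B)$. This gives Part 2.
\end{pf}

By Part 2, if $D(T)\le N^{-a}$ w.h.p.\ for every choice of regularizations at small enough scales, then the same is true of vanishing-cutoff solutions.
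Indeed, for each $N$ one can choose $n$ so large that $\PP(D(T)>N^{-a})\le\PP(D^n(T)>N^{-a})+1/N$.
In the proofs below we therefore consider only~\eqref{eq:system}.

\section{Propagation of Chaos with Noise}\label{sect:noise}

\begin{theorem}\label{thm:noise}
Let $d\ge3$, $\sigma>0$ and $1<\gamma<d-1$. Let $K$ be an odd force of order $\gamma$, let $\rho$ be a bounded solution of~\eqref{eq:pde} on $[0,T]$, and let
\[
0<a<\min\Big\{\frac12~,~1-\frac\gamma d~,~\frac{d-1-\gamma}{\gamma-1}\Big\}.
\]
Then $D(T)\le N^{-a}$ w.h.p. This holds for arbitrary regularizations at scales $\ep_N\le N^{-1/(\gamma-1)}$, and for arbitrary vanishing-cutoff solutions.
\end{theorem}

The main example is $K(x)=-\lambda x/|x|^{s+2}$ with $0<s<d-2$ and any $\lambda>0$, for which $\gamma=s+1$.
Solutions of~\eqref{eq:pde} may then blow up, and the theorem applies to every $T$ before the blow-up time.
Taking $\gamma$ slightly above $1$ also covers logarithmic attraction, $s=0$, of arbitrary strength in dimensions $d\ge3$.

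As the range of $a$ is open, it suffices to verify (A) and (B) of Proposition~\ref{prop:reduction}. Choose $\beta$ with
\[
\frac{1+a}{d-2}<\beta<\frac1{\gamma-1},\qquad\text{and put}\qquad r=N^{-\beta},\quad \eta=Nr^{d-2},\quad \kappa=\frac{r^{1-\gamma}}{N}.
\]
Then $\ep_N\le r$, and each of $N^a\eta$, $\kappa$ and $r/R$ is a negative power of $N$.
Fix an integer $k$ for which $N\eta^k$ is also a negative power of $N$.

\subsection{Families}

\begin{definition}
Given finitely many continuous paths, two labels are \emph{linked} at time $t$ if their paths were within distance $r$ of each other at some time $s\le t$.
The \emph{families} at time $t$ are the connected components of this relation. We write $i\sim_tj$ if $i$ and $j$ are in the same family.
\end{definition}

Families can merge but never split. Their members need not stay close to each other.

For $A\subset[N]$, positions $x=(x_i)_{i\in A}$ and continuous paths $W=(W_i)_{i\in A}$ starting at zero, let $\calZ_A(x,W)$ be the solution $Z$ of
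\begin{equation}\label{eq:family}
Z_i(t)=x_i+W_i(t)+\frac1N\sum_{j\in A}\int_0^t\one_{\{i\sim_sj\}}\,\tK(Z_i-Z_j)\,ds,\qquad i\in A,
\end{equation}
where the families are those of $Z$. It exists, is unique and depends measurably on $(x,W)$:
between mergers~\eqref{eq:family} is an integral equation with Lipschitz coefficients, and there are fewer than $|A|$ mergers.
Uniqueness gives two properties.
\begin{itemize}[leftmargin=0.25in]
\item \emph{Translation.} Adding the same path to every $x_i+W_i$ adds it to every $Z_i$.
\item \emph{Locality.} If $A'\subset A$ is a union of families at every time $s<t$, then on $[0,t]$ the paths $(Z_i)_{i\in A'}$ are those given by $\calZ_{A'}$ with the same data.
\end{itemize}

In the particle system, particles of different families are more than $r$ apart. So the force exerted on $X_i$ by the other families is
\[
b_i(t)=\frac1N\sum_{j\not\sim_ti}K(X_{ij}),\qquad\text{and}\qquad
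|b_i|\le C_0\big(\Lambda_X+g_i\big),\quad g_i(t):=\frac1N\sum_{j\not\sim_ti}|X_{ij}|^{-\gamma}\one_{\{|X_{ij}|\le2R\}},
\]
for a constant $C_0$. Put $L=2C_0^2(M+1)^2T+1$ and define
\[
\theta=\tau\wedge\inf\Big\{t:\max_i\int_0^t|b_i|^2\,ds\ge L\Big\},\qquad
W_i(t)=\sqrt{2\sigma}\,B_i(t)+\int_0^{t\wedge\theta}b_i\,ds .
\]
For every $A\subset[N]$, let $Z^A=\calZ_A\big((X_i(0))_{i\in A},(W_i)_{i\in A}\big)$, defined on all of $[0,T]$.
By construction $X=Z^{[N]}$ on $[0,\theta]$. Hence, by locality,
\begin{equation}\label{eq:local}
\text{if $t\le\theta$ and $A$ is a union of families at all times $s<t$, then $X_i=Z_i^A$ on $[0,t]$ for $i\in A$.}
\end{equation}

Let $\PP^\circ$ be the law under which the $X_i(0)$ are as before, while the $W_i/\sqrt{2\sigma}$ are independent Brownian motions, independent of the initial positions.

\begin{lemma}\label{lem:girsanov}
Let $S\subset[N]$, and let $H$ be an event determined by $(X_i(0),W_i)_{i\in S}$. For every $p>1$,
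\[
\PP(H)\le\exp\big(p|S|L/(4\sigma)\big)\cdot\PP^\circ(H)^{1-1/p}.
\]
\end{lemma}

\begin{pf}
Let $h_i=b_i\one_{[0,\theta]}/\sqrt{2\sigma}$, so that $\sum_{i\in S}\int_0^T|h_i|^2\le|S|L/(2\sigma)$.
Girsanov's theorem provides an equivalent measure $\mathbb Q$, agreeing with $\PP$ at time zero,
under which the processes $B_i+\int h_i$, $i\in S$, are independent Brownian motions of the underlying filtration.
Thus $\mathbb Q(H)=\PP^\circ(H)$. The density $d\PP/d\mathbb Q$ is the exponential of a $\mathbb Q$-martingale minus half its quadratic variation,
so $\EE_{\mathbb Q}(d\PP/d\mathbb Q)^p\le\exp(p^2|S|L/(4\sigma))$. Now apply H\"older's inequality.
\end{pf}

\subsection{Volume of Encounters}

Call a path $W$ \emph{tame} if $|W(t)-W(s)|\le(\log N)\max\{r,|t-s|^{1/2}\}$ for all $s,t\in[0,T]$.
W.h.p.\ all the $W_i$ are tame. Indeed, the drift contributes at most $(L|t-s|)^{1/2}$.
For the Brownian parts, a union bound over a time grid of mesh $r^2$ gives a failure probability of at most $N^Ce^{-(\log N)^2/C}$.

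Let $|A|\le2k$, let the driving paths be tame, and let $Z=\calZ_A(x,W)$. Then
\begin{equation}\label{eq:modulus}
|Z_i(t)-Z_i(s)|\le C\ell\log N\qquad\text{whenever } \ell\in[r,1] \text{ and } |t-s|\le\ell^2 .
\end{equation}
To see this, note that over a time $\ell^2$ the forces between particles more than $\ell$ apart displace a particle by at most $C\ell^{2-\gamma}/N\le C\kappa\ell$.
Put them and $W_i$ into $z_i$, and apply Lemma~\ref{lem:confine} at scale $C\ell\log N$.

Consider two paths that satisfy~\eqref{eq:modulus}. The range of their difference is covered by $\lceil T/\ell^2\rceil$ balls of radius $C\ell\log N$.
So the set of vectors by which one path can be translated so as to come within $\ell$ of the other at some time has volume at most
\begin{equation}\label{eq:sausage}
V(\ell):=C(\log N)^d\,\ell^{d-2}.
\end{equation}

The \emph{relative volume} of a translation-invariant subset of $(\rr^d)^A$ is its Lebesgue measure in the coordinates $(x_j-x_i)_{j\ne i}$.
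It does not depend on the choice of $i\in A$. For $|A|=1$ the whole space has relative volume one.

\begin{lemma}\label{lem:volume}
Let $|A|\le2k$ and fix tame paths $(W_i)_{i\in A}$.
The set of $x$ for which $\calZ_A(x,W)$ forms a single family by time $T$ has relative volume at most $CV(r)^{|A|-1}$.
\end{lemma}

\begin{pf}
We use induction on $|A|$. Let $|A|\ge2$, and let $t$ be the first time at which there is a single family.
Consider the families just before $t$, or the singletons if $t=0$. The links present at time $t$ join them into a connected graph.
Deleting one edge of a spanning tree splits $A$ into two nonempty sets $A'$ and $A''$.
By locality, each of $\calZ_{A'}$ and $\calZ_{A''}$ forms a single family by time $t$, and some path $i$ of the first is then within $r$ of some path $j$ of the second.

There are boundedly many choices of $(A',A'',i,j)$. For each of them, use as coordinates the relative positions within $A'$, those within $A''$, and $x_j-x_i$.
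This change of variables has unit Jacobian. With the first two fixed, varying $x_j-x_i$ translates one subsystem rigidly against the other.
By~\eqref{eq:sausage}, the admissible values of $x_j-x_i$ have volume at most $V(r)$.
Fubini's theorem and the induction hypothesis give the bound $CV(r)^{|A'|-1}V(r)^{|A''|-1}V(r)$.
\end{pf}

Call $A\subset[N]$ a \emph{block} if $1\le|A|\le2k$, the paths $(W_i)_{i\in A}$ are tame, and $Z^A$ forms a single family by time $T$.
An \emph{$n$-pattern of size $m$} is a list of disjoint blocks $A_0,\dots,A_n$ with $\sum_q|A_q|=m$, each with a marked label $i_q\in A_q$.
Its \emph{gaps} are the functions $G_q(t)=|Z^{A_q}_{i_q}(t)-Z^{A_0}_{i_0}(t)|$, $1\le q\le n$.

\begin{lemma}\label{lem:pattern}
Fix $n\ge0$, $m\ge n+1$ and $\delta>0$. For $N$ large, uniformly in $\ell$ and $t$, the following hold.
\begin{enumerate}
\item For $\ell\in[r,1]$, the expected number of $n$-patterns of size $m$ with $\min_{[0,T]}G_q\le\ell$ for all $q$
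is at most $N^{1+\delta}\,\eta^{m-n-1}\,(N\ell^{d-2})^n$.
\item For $\ell\ge r$ and $t\in[0,T]$, the expected number of $n$-patterns of size $m$ with $G_q(t)\le\ell$ for all $q$
is at most $N^{1+\delta}\,\eta^{m-n-1}\,(N\ell^{d})^n$.
\end{enumerate}
\end{lemma}

\begin{pf}
There are at most $CN^m$ choices of the sets and their marks. Fix one, work under $\PP^\circ$, and condition on tame driving paths.
The joint density of the $m$ initial positions is at most $\rho_0(x_{i_0})\|\rho_0\|_\infty^{m-1}$.
Use as coordinates $x_{i_0}$, the relative positions within each $A_q$, and the offsets $x_{i_q}-x_{i_0}$.
Given the relative positions, each offset is restricted to a set of volume at most $U$, where $U=V(\ell)$ in Part 1 and $U=C\ell^d$ in Part 2.
By Lemma~\ref{lem:volume}, the probability under $\PP^\circ$ is at most $CV(r)^{m-n-1}U^n$.

This bound is at least a fixed power of $1/N$. So Lemma~\ref{lem:girsanov}, with $p$ large, transfers it to $\PP$ at the cost of a factor $CN^{\delta/2}$.
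The constants and logarithms are absorbed by another factor $N^{\delta/2}$.
\end{pf}

\subsection{Proof of Theorem~\ref{thm:noise}}

\begin{pf}
Fix a small $\delta>0$, and let $\calS=\{2^jr: j\ge0,\ 2^jr\le4R\}$, a set of $O(\log N)$ scales.

\parabold{Step 1: families stay small.}
Assume that all the $W_i$ are tame, and suppose that a family of more than $k$ labels first appears at a time $t\le\theta$.
It is assembled from earlier families of at most $k$ labels each (singletons if $t=0$).
Adding these one at a time along links, we obtain a connected union $A$ with $k<|A|\le2k$. By~\eqref{eq:local}, $A$ is a block.
Lemma~\ref{lem:pattern} with $n=0$ bounds the expected number of such blocks by $N^{1+o(1)}\eta^k\to0$.

So w.h.p.\ all paths $W_i$ are tame and all families at time $\theta$ have at most $k$ labels. We work on this event, and call these the \emph{final} families.
By~\eqref{eq:local}, each final family $A$ is a block and its particles follow $Z^A$ on $[0,\theta]$.
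In particular every $X_i$ satisfies~\eqref{eq:modulus} on $[0,\theta]$.

\parabold{Step 2: no ball is crowded.}
Let $t$ belong to a grid of mesh $r^2$ in $[0,T]$, and let $\ell=2^jR\le8$ with $j\ge0$.
If $t\le\theta$, let $\nu_i$ be the number of final families, other than that of $i$, with a member within $\ell$ of $X_i(t)$.
There are then at least $\nu_i(\nu_i-1)\cdots(\nu_i-n+1)$ patterns of the kind counted in Part 2 of Lemma~\ref{lem:pattern}.
Since $N\ell^d\ge1$, Markov's inequality bounds the probability that $\max_i\nu_i>N^{\delta/2}\cdot N\ell^d$ by $CN^{2-n\delta/2}$.
Taking $n$ large, we may sum this over all $t$ and $\ell$.

At most $k(1+\nu_i)$ particles lie within $\ell$ of $X_i(t)$. Between grid times the particles move by at most $Cr\log N=o(R)$.
So the particles occupying a ball of radius $\ell\ge R$ at some time were, at the preceding grid time, within $3\ell$ of any one of them. Hence w.h.p.
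\begin{equation}\label{eq:count}
\text{at all times $t\le\theta$, every ball of radius $\ell\in[R,1]$ contains at most $N^{1+\delta}\ell^d$ particles.}
\end{equation}

\parabold{Step 3: encounters are few.}
Let $n_i(\ell)$ be the number of $j\ne i$ with $\min_{[0,\theta]}|X_{ij}|\le\ell$. We claim that w.h.p., for all $\ell\in\calS$,
\begin{equation}\label{eq:few}
\max_in_i(\ell)\le N^\delta\big(1+N\ell^{d-2}\big),\qquad\sum_in_i(\ell)\le N^{2+\delta}\ell^{d-2}.
\end{equation}
For the first bound, let $\nu_i$ now count the other final families with a member that comes within $\ell$ of $X_i$ during $[0,\theta]$.
Then $n_i(\ell)\le k(1+\nu_i)$. As in Step 2, Part 1 of Lemma~\ref{lem:pattern} bounds the probability that
$\max_i\nu_i>N^{\delta/2}(1+N\ell^{d-2})$ by $CN^{2-n\delta/2}$.

For the second bound, each pair $(i,j)$ counted by the sum either gives a $1$-pattern as in Part 1, or lies in a single block of size at least two.
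The expected numbers of such pairs are at most $N^{2+o(1)}\ell^{d-2}$ and $N^{1+o(1)}\eta=N^{2+o(1)}r^{d-2}$, respectively.
Markov's inequality and a union bound over $\calS$ prove~\eqref{eq:few}.

\parabold{Step 4: encounters between families are brief.}
We claim that w.h.p., for all $i\ne j$ and $\ell\in\calS$,
\begin{equation}\label{eq:brief}
\int_0^\theta\one_{\{i\not\sim_tj,\ |X_{ij}|\le\ell\}}\,dt\le N^\delta\ell^2 .
\end{equation}
Let $t_{ij}$ be the minimum of $\theta$ and the time at which $i$ and $j$ enter the same family. We may assume that $t_{ij}>0$.
Let $A\ni i$ and $A'\ni j$ be their families just before $t_{ij}$. By~\eqref{eq:local}, the left side of~\eqref{eq:brief} is at most
\[
O=\int_0^T\one_{\{|Z_i^A-Z_j^{A'}|\le\ell\}}\,dt .
\]

Now fix any disjoint sets $A\ni i$ and $A'\ni j$ of at most $k$ labels each, and work under $\PP^\circ$.
Let $\overline W_A$ denote the average of the paths $W_q$, $q\in A$. By the translation property,
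\[
Z_i^A-Z_j^{A'}=(\overline W_A-\overline W_{A'})+\psi ,
\]
where $\psi$ depends only on the initial positions and on the centered paths $W_q-\overline W_A$, $q\in A$, and $W_q-\overline W_{A'}$, $q\in A'$.
Thus $\psi$ is independent of $\overline W_A-\overline W_{A'}$, which is a Brownian motion with variance at least $4\sigma/k$ per coordinate and unit time.
Condition on $\psi$. Given the past at any time, the expected remaining contribution to $O$ is at most
\[
\int_0^\infty\min\{1,C\ell^dt^{-d/2}\}\,dt\le C\ell^2,
\]
because $d\ge3$. Iterating this over ordered times (Khasminskii's argument) gives $\EE^\circ O^n\le n!\,(C\ell^2)^n$ for all $n$.
So $\PP^\circ(O>N^\delta\ell^2)$ decays faster than any power of $N$, and by Lemma~\ref{lem:girsanov} so does $\PP(O>N^\delta\ell^2)$.
There are only polynomially many choices of $(A,A',i,j,\ell)$, and~\eqref{eq:brief} follows.

\parabold{Step 5: conclusion.}
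For $p>0$ and $r<|x|\le2R$ we have $|x|^{-p}\le2^p\sum_{\ell\in\calS}\ell^{-p}\one_{\{|x|\le\ell\}}$.
By~\eqref{eq:count}, the sum defining $g_i$ has at most $CN^\delta$ nonzero terms.
The Cauchy--Schwarz inequality,~\eqref{eq:few} and~\eqref{eq:brief} give, for every $i$,
\[
\int_0^\theta g_i^2\,dt~\le~\frac{CN^{3\delta}}{N^2}\sum_{\ell\in\calS}\ell^{2-2\gamma}\big(1+N\ell^{d-2}\big)
~\le~CN^{3\delta}\sum_{\ell\in\calS}\big(\kappa^2+\kappa\,\ell^{d-1-\gamma}\big).
\]
Here we used $\ell^{1-\gamma}/N\le\kappa$. The right side tends to zero when $\delta$ is small.
Since $\Lambda_X\le M+1$ on $[0,\theta)$, it follows that w.h.p.\ $\max_i\int_0^\theta|b_i|^2<L$. Hence $\theta=\tau$, and~\eqref{eq:count} is property (A).

By~\eqref{eq:few} with $\ell=r$, the fraction of particles whose final family is not a singleton is at most $N^\delta\eta$. Each of them contributes at most $1/N$ to $e(\tau)$.
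Every other particle satisfies $\sup_{t\le\tau}|E_i(t)|\le C\int_0^\tau g_i\,dt$. Using~\eqref{eq:brief} and the second bound of~\eqref{eq:few},
\[
e(\tau)~\le~N^\delta\eta+\frac C{N^2}\sum_{\ell\in\calS}\ell^{-\gamma}\cdot N^{2+\delta}\ell^{d-2}\cdot N^\delta\ell^2
~\le~N^\delta\eta+CN^{2\delta}R^{d-\gamma}.
\]
As $R^{d-\gamma}=N^{-(1-\gamma/d)}$, this is at most $N^{-a}$ for $\delta$ small and $N$ large. This is property (B).
\end{pf}

\section{Propagation of Chaos without Noise}\label{sect:det}

Without noise, an attracting pair can collide in unit time from a distance of order $N^{-1/(\gamma+1)}$.
Independent initial positions contain about $N^{2-d/(\gamma+1)}$ pairs this close.
The earlier threshold $\gamma=d/2-1$ is the point at which such pairs appear. The next theorem shows that they are harmless throughout the sub-Coulomb range.

\begin{theorem}\label{thm:det}
Let $d\ge2$, $\sigma=0$ and $0<\gamma<d-1$. Let $K$ be an odd force of order $\gamma$, let $\rho$ be a bounded solution of~\eqref{eq:pde} on $[0,T]$,
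and let $0<a<\min\{1/2,\,1-\gamma/d\}$.
Then $D(T)\le N^{-a}$ w.h.p. This holds for arbitrary regularizations at scales $\ep_N\le N^{-1/(\gamma+1)}$, and for arbitrary vanishing-cutoff solutions.
\end{theorem}

Lemma~\ref{lem:girsanov} is no longer available. In its place, we show that small groups are carried along by a Lipschitz flow.
Such a flow shrinks distances and volumes by a bounded factor only, so any crowding can be traced back to time zero.

\subsection{Proof of Theorem~\ref{thm:det}}

\begin{pf}
We again verify (A) and (B). Let $r=N^{-\beta}$ with $1/d<\beta<1/(\gamma+1)$, and take $\beta$ so close to $1/(\gamma+1)$ that $Nr^{d+1}\le R^{d-\gamma}$.
This is possible because $\gamma+1<d$. Fix $0<\delta<1-\beta(\gamma+1)$ and an integer $k>1/(\beta d-1)$.

\parabold{Step 1: the initial configuration.}
W.h.p.\ $\Lambda_X(0)\le M$, by Lemma~\ref{lem:Y}, and
\begin{enumerate}
\item[(i)] no $k+1$ initial positions have diameter at most $r\log N$;
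\item[(ii)] every ball of radius $\ell\ge R$ contains at most $CN^{1+\delta/2}\ell^d$ initial positions.
\end{enumerate}
Indeed, (i) fails with probability at most $N^{k+1}(Cr\log N)^{dk}\to0$.
For (ii) it suffices to consider balls centered at a particle, with radii $\ell=2^jR\le4$.
The number of other particles in such a ball has $n$-th factorial moment at most $(CN\ell^d)^n$, and we apply Markov's inequality with $n$ large.
We work on these events.

Write~\eqref{eq:system} as
\[
\dot X_i=v_t(X_i)+\sum_jF_{ij},\qquad v_t(y)=\frac1N\sum_jK_r(y-X_j),\qquad F_{ij}=\frac1N(\tK-K_r)(X_{ij}).
\]
Then $F_{ij}=-F_{ji}$, and $F_{ij}=0$ when $|X_{ij}|>2r$.
Define $\Lambda'$ like $\Lambda_X$, with $w_r$ in place of $w_R$, and let $\theta=\tau\wedge\inf\{t:\Lambda'(t)\ge M+2\}$.
By~\eqref{eq:kernel}, there is a constant $L$ such that $v_t$ is $L$-Lipschitz for $t<\theta$. Put
\[
C_*=2^{\lceil2c_kLT\rceil}(1+4c_k),\qquad\Gamma=e^{LT}(2C_*+3).
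\]

\parabold{Step 2: forming groups.}
For a set $A$ of labels let $s_A=r+\diam A$, where diameters and distances refer to the initial positions.
Start from singletons. As long as two groups satisfy $\dist(A,A')<\Gamma\max\{s_A,s_{A'}\}$, merge them.
A merger gives $s_{A\cup A'}\le(\Gamma+2)\max\{s_A,s_{A'}\}$, so $s_A\le(\Gamma+2)^{|A|-1}r$ throughout.
The first group with more than $k$ labels would have at most $2k$, and would violate (i) for $N$ large. The procedure therefore ends with a partition in which
\[
|A|\le k,\qquad s_A\le Cr,\qquad\dist(A,A')\ge\Gamma\max\{s_A,s_{A'}\}\quad(A\ne A').
\]

\parabold{Step 3: groups follow the flow and stay apart.}
For each group $A$, let $y_A$ solve $\dot y_A=v_t(y_A)$, starting from the position of one of its members.
Let $\theta'$ be the minimum of $\theta$ and the first time at which particles of different groups are within $2r$ of each other.
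On $[0,\theta']$, the paths $x_i=X_i-y_A$, $i\in A$, satisfy
\begin{equation}\label{eq:relative}
\dot x_i=v_t(X_i)-v_t(y_A)+\sum_{j\in A}F_{ij}.
\end{equation}
Take a subinterval of length at most $1/(2c_kL)$. Let $m_0$ be the value of $\max_{i\in A}|x_i|$ at its left end, and $m_1$ the maximum over the subinterval.
Lemma~\ref{lem:confine} applies with $\ell=2r+m_1/(2c_k)$, and gives $m_1\le m_0+2c_kr+m_1/2$, that is, $m_1\le2m_0+4c_kr$. Iterating,
\begin{equation}\label{eq:tube}
|X_i(t)-y_A(t)|\le C_*s_A\qquad(i\in A,\ t\le\theta').
\end{equation}
Also $|y_A(t)-y_{A'}(t)|\ge e^{-LT}|y_A(0)-y_{A'}(0)|$.
So at time $\theta'$, particles of different groups $A,A'$ are at distance at least $(\Gamma e^{-LT}-2C_*)\max\{s_A,s_{A'}\}\ge3r$.
Hence $\theta'=\theta$. The same two inequalities give
\begin{equation}\label{eq:back}
|X_{ij}(0)|\le C\big(|X_{ij}(t)|+r\big)\qquad\text{for all $i,j$ and all $t\le\theta$.}
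\end{equation}

\parabold{Step 4: conclusion.}
By~\eqref{eq:back}, the particles in a ball of radius $\ell\ge R$ at a time $t\le\theta$ started in a ball of radius $C\ell$.
By (ii), there are at most $N^{1+\delta}\ell^d$ of them for $N$ large. Since $w_r=w_R$ outside the ball of radius $R$,
\[
\Lambda'(\theta)\le\Lambda_X(\theta)+N^{\delta-1}r^{-\gamma-1}\le M+1+o(1).
\]
Thus $\theta=\tau$, and property (A) holds.

We split $E_i$ into $\sum_j\int F_{ij}$ and $\frac1N\sum_j\int(K_r-K_R)(X_{ij})$.
The first part vanishes if the group of $i$ is a singleton.
Otherwise $i$ starts within $Cr$ of another particle, and the first part is at most $Cr$ by~\eqref{eq:relative} and~\eqref{eq:tube}.
In the second part only pairs with $r\le|X_{ij}(t)|\le2R$ contribute, and for them $|X_{ij}(0)|\le C|X_{ij}(t)|$ by~\eqref{eq:back}. Therefore
\[
e(\tau)~\le~\frac{Cr}N\sum_{i\ne j}\one_{\{|X_{ij}(0)|\le Cr\}}+\frac C{N^2}\sum_{i\ne j}|X_{ij}(0)|^{-\gamma}\one_{\{|X_{ij}(0)|\le CR\}} .
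\]
The right side has expectation at most $C(Nr^{d+1}+R^{d-\gamma})\le CN^{-(1-\gamma/d)}$. Markov's inequality gives property (B).
\end{pf}

\begin{thebibliography}{99}

\bibitem{BDJ} D.~Bresch, M.~Duerinckx and P.-E.~Jabin.
A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

\bibitem{BJW} D.~Bresch, P.-E.~Jabin and Z.~Wang.
Mean field limit and quantitative estimates with singular attractive kernels. \emph{Duke Math. J.} 172, 2023.

\bibitem{CCH} J.~A.~Carrillo, Y.-P.~Choi and M.~Hauray.
The derivation of swarming models: mean-field limit and Wasserstein distances.
In \emph{Collective Dynamics from Bacteria to Crowds}, Springer, 2014.

\bibitem{CHJ} L.~Chen, A.~Holzinger and A.~J\"ungel.
Fluctuations around the mean-field limit for attractive Riesz potentials in the moderate regime. arXiv:2405.15128.

\bibitem{FJ} N.~Fournier and B.~Jourdain.
Stochastic particle approximation of the Keller--Segel equation and two-dimensional generalization of Bessel processes.
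\emph{Ann. Appl. Probab.} 27, 2017.

\bibitem{GQ} D.~Godinho and C.~Qui\~ninao.
Propagation of chaos for a subcritical Keller--Segel model. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 51, 2015.

\bibitem{HR} A.~Hammond and F.~Rezakhanlou.
The kinetic limit of a system of coagulating Brownian particles. \emph{Arch. Ration. Mech. Anal.} 185, 2007.

\bibitem{HRZ} Z.~Hao, M.~R\"ockner and X.~Zhang.
Strong convergence of propagation of chaos for McKean--Vlasov SDEs with singular interactions. \emph{SIAM J. Math. Anal.} 56, 2024.

\bibitem{Hauray} M.~Hauray.
Wasserstein distances for vortices approximation of Euler-type equations. \emph{Math. Models Methods Appl. Sci.} 19, 2009.

\bibitem{HS} R.~M.~H\"ofer and R.~Schubert.
Propagation of chaos for first-order mean-field systems with non-attractive moderately singular interaction. arXiv:2509.14022.

\bibitem{JW} P.-E.~Jabin and Z.~Wang.
Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels. \emph{Invent. Math.} 214, 2018.

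\bibitem{JTT} J.-F.~Jabir, D.~Talay and M.~Toma\v{s}evi\'c.
Mean-field limit of a particle approximation of the one-dimensional parabolic--parabolic Keller--Segel model without smoothing.
\emph{Electron. Commun. Probab.} 23, 2018.

\bibitem{Lanford} O.~E.~Lanford III.
Time evolution of large classical systems. In \emph{Dynamical Systems, Theory and Applications}, Lecture Notes in Physics 38, Springer, 1975.

\bibitem{MP} C.~Marchioro and M.~Pulvirenti.
\emph{Mathematical Theory of Incompressible Nonviscous Fluids}, Chapter 4. Springer, 1994.

\bibitem{NS} Q.~H.~Nguyen and S.~Serfaty.
Singular mean-field limits via a multiscale mollification metric. arXiv:2607.10686.

\bibitem{ORT} C.~Olivera, A.~Richard and M.~Toma\v{s}evi\'c.
Quantitative particle approximation of nonlinear Fokker--Planck equations with singular kernel.
\emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 24, 2023.

\bibitem{RS} M.~Rosenzweig and S.~Serfaty.
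Global-in-time mean-field convergence for singular Riesz-type diffusive flows. \emph{Ann. Appl. Probab.} 33, 2023.

\bibitem{Serfaty} S.~Serfaty, with an appendix by M.~Duerinckx and S.~Serfaty.
Mean field limit for Coulomb-type flows. \emph{Duke Math. J.} 169, 2020.

\bibitem{Sznitman} A.-S.~Sznitman.
Topics in propagation of chaos. In \emph{\'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIX}, Lecture Notes in Mathematics 1464, Springer, 1991.

\end{thebibliography}

\appendix

\section{Missing Proofs in Section~\ref{sect:prelim}}\label{app:prelim}

\begin{pfof}{the bounds~\eqref{eq:kernel}}
The first bound follows from Definition~\ref{def:force} and the product rule.
For the second, let $|x|\le|y|$ and $m=\max\{|x|,\ell\}$. We have
\[
|K_\ell(x)|+|K_\ell(y)|\le C(1+m^{-\gamma})\le2C\min\{m,1\}\,w_\ell(x),
\]
which suffices when $|x-y|\ge\frac12\min\{m,1\}$.
Otherwise $|x-y|\le1$, and every $z$ on the segment from $x$ to $y$ has $\max\{|z|,\ell\}\ge m/2$.
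So $|\nabla K_\ell(z)|\le Cw_\ell(x)$ on that segment.
\end{pfof}

\begin{pfof}{Lemma~\ref{lem:Y}}
Let $\alpha=1-(\gamma+1)/d>0$. Fix $t$ and $i$, and condition on $Y_i(t)$.
The variables $\xi_j=w_R(Y_i-Y_j)/N$, $j\ne i$, are independent, lie in $[0,2N^{-\alpha}]$, and have total mean at most $\Lambda_0$.
Put $\lambda=N^\alpha/2$. Since $e^x\le1+2x$ on $[0,1]$, we have $\EE\exp(\lambda\sum_j\xi_j)\le e^{2\lambda\Lambda_0}$,
and so $\PP(\sum_j\xi_j\ge2\Lambda_0+1)\le e^{-\lambda}$. The omitted term $j=i$ is at most $2$.
Hence w.h.p.\ $\frac1N\sum_jw_R(Y_i-Y_j)\le2\Lambda_0+3$ for all $i$ and all $t$ in a grid of mesh $N^{-2}$.

Given $y\in\rr^d$, let $Y_i$ be the nearest particle. Then $|Y_i-Y_j|\le2|y-Y_j|$ for all $j$, so $w_R(y-Y_j)\le2^{\gamma+1}w_R(Y_i-Y_j)$.
Finally, since $u$ is bounded, w.h.p.\ no $Y_j$ moves by more than $R$ between consecutive grid times,
and such a move changes $w_R(y-Y_j)$ by a factor of at most $2^{\gamma+1}$.
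So $M=4^{\gamma+1}(2\Lambda_0+3)$ works.
\end{pfof}

\begin{pfof}{Proposition~\ref{prop:reduction}}
We work on the event of Lemma~\ref{lem:Y}.

\parabold{Step 1: the sampling error.}
Let $\zeta_i(t)=\frac1N\sum_jK_R(Y_i-Y_j)-u_t(Y_i)$.
Given $Y_i(t)$, its mean has size at most $C(R^{d-\gamma}+1/N)$, and its variance is at most
\[
\frac1N\sup_y\int|K_R(y-x)|^2\rho_t(x)\,dx\le\frac CN\big(\log N+R^{d-2\gamma}\big).
\]
Since $R^d=1/N$, this gives $\EE|\zeta_i(t)|\le C\big(N^{-1/2}(\log N)^{1/2}+N^{-(1-\gamma/d)}\big)$.
So w.h.p.\ $\frac1N\sum_i\int_0^T|\zeta_i|\,dt\le N^{-a}$.

\parabold{Step 2: stability up to time $\tau$.}
Subtracting the equations for $X_i$ and $Y_i$,
\[
X_i(t)-Y_i(t)=E_i(t)+\int_0^t\zeta_i\,ds+\frac1N\sum_j\int_0^t\big[K_R(X_i-X_j)-K_R(Y_i-Y_j)\big]\,ds .
\]
By~\eqref{eq:kernel}, the bracket is at most $C\big(w_R(X_i-X_j)+w_R(Y_i-Y_j)\big)(D_i+D_j)$ in norm.
We take the supremum in time, truncate at one, and average over $i$. Since $w_R$ is even, we obtain for $t\le\tau$
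\[
D(t)\le e(\tau)+N^{-a}+C\int_0^t(\Lambda_X+\Lambda_Y)\,D\,ds\le2N^{-a}+C(2M+1)\int_0^tD\,ds ,
\]
where we used (B). Gronwall's lemma gives $D(\tau)\le CN^{-a}$.

\parabold{Step 3: the stopping time equals $T$.}
Let $h=N^{-b}$ with $0<b<\min\{1/d,\,a/(\gamma+2)\}$, and use (A) with $\delta<b(d-1-\gamma)$. We have
\[
w_R(x)\le w_h(x)+\max\{|x|,R\}^{-\gamma-1}\one_{\{|x|\le h\}} .
\]
Evaluate this at $x=y-X_j(\tau)$ and average over $j$.
By (A) and a dyadic decomposition, the last term contributes at most $CN^\delta h^{d-1-\gamma}$.
For the first term, we replace $X_j$ by $Y_j$, using $w_h\le w_R$ and $|w_h(x)-w_h(x')|\le Ch^{-\gamma-2}\min\{1,|x-x'|\}$. Thus
\[
\Lambda_X(\tau)\le\Lambda_Y(\tau)+Ch^{-\gamma-2}D(\tau)+CN^\delta h^{d-1-\gamma}\le M+o(1).
\]
If $\tau<T$, continuity would force $\Lambda_X(\tau)\ge M+1$. Hence w.h.p.\ $\tau=T$, and Step 2 gives the bound on $D(T)$.
\end{pfof}

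\end{document}
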